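# Besicovitch's density theorem and Rademacher type

Claude

*Autonomous unpublished manuscript*

**Abstract.** Besicovitch's density theorem says that a measure with positive and finite 1-dimensional density almost everywhere is rectifiable. We prove that it holds in a Banach space if and only if the space has nontrivial Rademacher type. In that case the density need not exist: it suffices that the upper and lower densities have ratio close to 1. Our bound on the admissible ratio has the optimal order in terms of the dimension, and in $\ell_p$ as $p\downarrow1$. We also show that the theorems of Marstrand and Preiss in dimension $s>1$ fail in every infinite-dimensional Banach space, and that the Hausdorff density conjecture fails in every space of trivial type.

## 1. Introduction

In this note we determine the Banach spaces $X$ in which the following classical statement is true.

> **(D)** If $\mu$ is a measure on $X$ and $\lim_{r\downarrow0}\mu(B_r(x))/2r$ exists and is positive and finite for $\mu$-a.e. $x$, then $\mu$ is 1-rectifiable.

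Banach spaces are real, measures are finite Radon measures, and $B_r(x)$ is the open ball. A measure is *$m$-rectifiable* if it is carried by countably many Lipschitz images of subsets of $\mathbb R^m$. We write $\Theta^s_*(\mu,x)$ and $\Theta^{*s}(\mu,x)$ for the lower and upper limits of $\mu(B_r(x))/(2r)^s$. The densities of a set $E$ are those of $\mathcal H^s\llcorner E$, where $\mathcal H^s$ is built from sums of $s$-th powers of diameters.

The following number measures the stability of (D).

**Definition 1.1.** We denote by $\omega(X)$ the supremum of those $\varepsilon\ge0$ for which every measure $\mu$ on $X$ satisfying
$$0<\Theta^{*1}(\mu,x)<(1+\varepsilon)\,\Theta^1_*(\mu,x)<\infty\qquad\text{for $\mu$-a.e. }x\tag{1.1}$$
is 1-rectifiable.

Recall that $X$ has *nontrivial type* if there are $p>1$ and $T<\infty$ such that $\mathbb E\|\sum\pm x_i\|^p\le T\sum\|x_i\|^p$ for all finite families in $X$, with independent uniform signs.

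**Theorem 1.2.** *For a Banach space $X$ the following are equivalent.*

- (a) *$X$ has nontrivial type.*
- (b) *$\omega(X)>0$.*
- (c) *Statement (D) holds in $X$.*
- (d) *Every compact $E\subset X$ with $\mathcal H^1(E)<\infty$ whose density exists and is positive $\mathcal H^1$-a.e. is 1-rectifiable.*

Densities change when the norm is replaced by an equivalent one, but the theorem shows that the validity of (D) does not. Thus (D) holds for every equivalent norm on $L^p$, $1<p<\infty$. It fails for every equivalent norm on the reflexive space $(\bigoplus_n\ell_1^n)_{\ell_2}$, including the smooth and strictly convex ones.

Besicovitch [Bes38] proved the density theorem for sets in the plane. Morse and Randolph [MR44] treated planar measures and obtained $\omega(\mathbb R^2)\ge\frac1{100}$, and Moore [Moo50] extended this to $\mathbb R^n$. For $s$-dimensional densities in $\mathbb R^n$, Marstrand [Mar64] showed that $s$ must be an integer, and Preiss [Pre87] proved rectifiability.

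A companion question is Besicovitch's $\frac12$ problem, on the lower density which forces a *set* to be rectifiable. Preiss and Tišer [PT92] bounded this threshold in all metric spaces. De Lellis, Glaudo, Massaccesi and Vittone [DGMV] lowered it to $0.7$ in the plane. Wang and Zhao [WZ] have now proved the conjectured value $\frac12$ in Hilbert spaces, and they suggest using densities to classify Banach spaces. Theorem 1.2 is such a classification for (D). It does not follow from threshold theorems, which say nothing about sets whose density exists and is at most $\frac12$.

The closest earlier work is due to Bate [Bat]. He showed that (D) fails in $\ell_1$, by means of a Hamming cube with weights $2^i$. He also classified the metric spaces in which every ball of radius $r$ has measure exactly $r$, and deduced (D) in uniformly convex spaces. The implication (a)⇒(c) can be obtained from his structure theorem together with the linear argument of Section 5. We give instead a direct, quantitative proof of (a)⇒(b), which uses neither tangent spaces nor the classification. It has three steps.

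1. A purely unrectifiable set has a gap around which the measure is almost uniform. This is a form of the pair condition of [PT92] and [DGMV, Section 6].
2. A gap of size $g$ forces a gap of size almost $2g$, and iterating this produces an almost isometric weighted cube. The saturation of balls behind this step goes back to Besicovitch's circle pairs and is used, in the exact case, in [Bat].
3. The edges at one vertex of the cube span an almost isometric copy of $\ell_1^n$.

For the converse we place Bate's example inside an arbitrary space of trivial type. The density must exist exactly, so the distortion has to tend to 1 at small scales.

The same construction gives two further results. In dimension $s>1$ the density theorem fails in *every* infinite-dimensional space (Theorem 2.5), so its range of validity in infinite dimensions is completely determined for $s\ge1$. Moreover, every space of trivial type contains purely unrectifiable sets of Hausdorff density one (Theorem 2.4).

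We do not prove the converse of the last statement; it is left as Conjecture 8.1. Nor do we improve the Euclidean constant $\frac1{100}$ or any bound in the $\frac12$ problem.

## 2. Main results

The quantitative statements involve the following moduli.

**Definition 2.1.** For $n\ge2$ let
$$\eta_n(X):=n-\sup_{\|x_1\|,\dots,\|x_n\|\le1}\ \min_{\pm}\Big\|\sum_{i=1}^n\pm x_i\Big\|.$$

By Pisier's theorem [Pis73], $X$ has nontrivial type if and only if $\eta_n(X)>0$ for some $n$.

We will use the following observation twice. If $\|x_i\|\le a_i$ and $\|\sum\pm x_i\|\ge\sum a_i-\eta$ for all choices of signs, then
$$\Big\|\sum c_ix_i\Big\|\ge\sum|c_i|(a_i-\eta)\qquad\text{for all real }c_i.\tag{2.1}$$
Indeed, a norming functional $\varphi$ of $\sum\operatorname{sign}(c_i)x_i$ satisfies $\operatorname{sign}(c_i)\varphi(x_i)\ge a_i-\eta$ for each $i$.

**Theorem 2.2.** *There is an absolute constant $c>0$ such that, for every Banach space $X$ and every $n\ge2$:*

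- (i) *$\omega(X)\ge c\,2^{-n}\min\{\eta_n(X),1\}$;*
- (ii) *if $\eta_n(X)+2^{2-n}<\frac12$, then $\omega(X)\le2\eta_n(X)+2^{3-n}$.*

Both factors in the lower bound have the right order.

**Corollary 2.3.** *There are absolute constants $c,C>0$ with the following properties.*

- (i) *Every $d$-dimensional normed space satisfies $\omega(X)\ge c\,2^{-d}$, while $\omega(\ell_1^d)\le2^{3-d}$ for $d\ge4$.*
- (ii) *For $1<p\le2$ we have $c(p-1)\le\omega(\ell_p)\le C(p-1)$.*

We come next to the negative results.

**Theorem 2.4.** *Let $X$ have trivial type. For every integer $m\ge1$ there is a compact, purely $m$-unrectifiable set $E\subset X$ with $0<\mathcal H^m(E)<\infty$ whose density exists $\mathcal H^m$-a.e. The density equals $\frac12$ if $m=1$, and equals $1$ if $m\ge2$.*

**Theorem 2.5.** *Let $X$ be infinite-dimensional and let $s>1$ be real. There is a compact arc $E\subset X$ with $0<\mathcal H^s(E)<\infty$ whose density equals $2^{1-s}$ at $\mathcal H^s$-a.e. point. If $s$ is an integer, then $E$ is purely $s$-unrectifiable.*

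Theorem 2.2 and Corollary 2.3 are proved in Sections 3–5, and the last two theorems in Sections 6–7.

*Proof of Theorem 1.2.* Pisier's theorem and Theorem 2.2(i) give (a)⇒(b). The implications (b)⇒(c)⇒(d) are immediate, since a set of finite measure has finite upper density almost everywhere. Theorem 2.4 with $m=1$ gives (d)⇒(a). ∎

Besides the density theorems of [Fed69, 2.10.19], we use two results of Kirchheim [Kir94]. An $m$-rectifiable set of finite measure in a metric space has density 1 almost everywhere. If its measure is positive, it contains a bi-Lipschitz image of a compact subset of $\mathbb R^m$ of positive measure.

## 3. Gaps in purely unrectifiable sets

The use of locally constant Lipschitz functions in the next proof follows [AGPP22] and [WZ].

**Lemma 3.1.** *Let $0<\varepsilon<\frac12$ and $r_0>0$. Let $\mu$ be a measure on $X$ and $K\subset X$ a compact set with $\mu(K)>0$. Assume that $\mu(K\cap\Gamma)=0$ for every Lipschitz curve $\Gamma$, and that*
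$$r\le\mu(B_r(x))\le(1+\varepsilon)r\qquad\text{for }x\in K,\ 0<r\le r_0.\tag{3.1}$$
*Then for every $M\ge1$ there are a partition $K=K_1\sqcup K_2$ into nonempty compact sets and a point $a\in K_1$ such that*
$$g:=\operatorname{dist}(K_1,K_2)=\operatorname{dist}(a,K_2)\le r_0/M,\qquad\mu(B_{Mg}(a)\setminus K)\le\varepsilon g.$$

*Proof.* By (3.1), $\mu$ and $\mathcal H^1$ are comparable on $K$. Hence we can fix $x\in K$ with $\mu(B_r(x)\setminus K)=o(r)$.

**Step 1: Locally constant functions.** For $\delta>0$ and $z\in K$, consider the chains $x=z_0,z_1,\dots,z_N=z$ in $K$. A step is *long* if its length is at least $\delta$. Let $f_\delta(z)$ be the infimum, over all chains, of the total length of the long steps. The function $f_\delta$ is 1-Lipschitz and locally constant, it increases as $\delta$ decreases, and $f_\delta(z)\le\|z-x\|$. We claim that $f_\delta(z)\to\|z-x\|$ as $\delta\downarrow0$.

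Suppose instead that $f_\delta(z)<\ell<\|z-x\|$ for all $\delta$. Take a chain whose long steps have total length less than $\ell$. Whenever two nonconsecutive points are at distance less than $\delta$, delete the points between them. This does not increase the total length of the long steps. At the end the points of even index are $\delta$-separated, so (3.1) gives $N\le4\mu(X)/\delta+1$ for $\delta\le r_0$.

The resulting polygonal curves have uniformly bounded length and lie in the compact set $\overline{\operatorname{conv}}\,K$. Parametrize them by arclength, and extend them by constants to a common interval. A subsequence converges uniformly to a 1-Lipschitz curve $\gamma$ from $x$ to $z$.

If $\gamma(t)\notin K$, then $t$ eventually belongs to a long step. By Fatou's lemma such times have measure at most $\ell$. Therefore $\mathcal H^1(K\cap\gamma)\ge\|z-x\|-\ell>0$, contrary to the hypothesis. This proves the claim. By Dini's theorem the convergence is uniform on $K$.

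**Step 2: Choice of the partition.** For small $r$ we have $\mu(K\cap B_{2r}(x))>\mu(B_r(x))$. So there is $y\in K$ with $r\le\|y-x\|<2r$. Choose $\delta$ so that $f:=f_\delta\ge\|\cdot-x\|-r/2$ on $K$.

The function $f$ takes finitely many values. Each $t\in(0,r/2)$ which is not one of them defines a partition
$$K_1^t=\{f<t\}\subset B_r(x),\qquad K_2^t=\{f>t\},$$
with $x\in K_1^t$ and $y\in K_2^t$. Let $g_t<2r$ be the distance between the two parts, attained at $a_t\in K_1^t$. We choose the same $a_t$ for equal partitions. Since $f$ is 1-Lipschitz, $|t-f(a_t)|\le g_t$.

Suppose that $\mu(B_{Mg_t}(a_t)\setminus K)>\varepsilon g_t$ for all these $t$. From this finite family select disjoint balls $B_{Mg_i}(a_i)$ so that every ball of the family meets a selected ball of at least the same radius. Then each $t$ satisfies $|t-f(a_i)|\le(2M+1)g_i$ for some $i$. Consequently
$$\frac r2\le2(2M+1)\sum_ig_i\le\frac{2(2M+1)}{\varepsilon}\,\mu\big(B_{(2M+1)r}(x)\setminus K\big)=o(r).$$
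This is false for small $r$, and the lemma follows. ∎

## 4. From a gap to a cube

This section is purely metric. We fix a compact metric space $(K,d)$ with a finite Borel measure $\nu$, and all balls are taken in $K$.

**Proposition 4.1.** *There is an absolute constant $C$ with the following property. Let $n\ge1$, $0<\varepsilon\le10^{-5}$ and $M=4\cdot3^n$. Suppose that $K=K_1\sqcup K_2$ with $K_1,K_2$ compact, that $o\in K_1$ satisfies $\operatorname{dist}(o,K_2)=\operatorname{dist}(K_1,K_2)=1$, and that*
$$|\nu(B_r(x))-r|\le\varepsilon\max\{r,1\}\qquad\text{for }x\in B_M(o),\ 0<r\le M.\tag{4.1}$$
*Then there are numbers $g_0,\dots,g_{n-1}$, with $\frac12\le g_0\le1$ and $|g_{k+1}/g_k-2|\le C\varepsilon$, and a map $P:\{0,1\}^n\to K$ such that*
$$\Big|d(P(\alpha),P(\beta))-\sum_{k=0}^{n-1}g_k|\alpha_k-\beta_k|\Big|\le C\varepsilon g_{n-1}\qquad\text{for all }\alpha,\beta.\tag{4.2}$$

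### 4.1. Two packing lemmas

In both lemmas $g>0$ and $0<\lambda\le\frac1{20}$. We call a point $x$ *good* if $|\nu(B_r(x))-r|\le\lambda g$ for all $r\le3g$.

**Lemma 4.2.** *Let $K=K_1\sqcup K_2$ with $\operatorname{dist}(K_1,K_2)\ge(1-\lambda)g$. Let $a\in K_1$ and $b\in K_2$ satisfy $d(a,b)\le(1+\lambda)g$, and assume that all points of $B_{3g}(a)$ are good. Then:*

- (i) *each $y\in K_1$ satisfies either $d(a,y)\le(1+5\lambda)g$ or $d(a,y)\ge(2-6\lambda)g$;*
- (ii) *each $y\in K_2$ satisfies $d(a,y)\ge g+\min\{d(b,y),g\}-13\lambda g$.*

*Proof.* Normalize $g=1$ and put $h=1-\lambda$. For $0\le t\le h$, the balls $B_h(a)\subset K_1$ and $B_t(b)\subset K_2$ are disjoint and lie in $B_{1+\lambda+t}(a)$. Hence
$$R_t:=B_{1+\lambda+t}(a)\setminus\big(B_h(a)\cup B_t(b)\big)$$
has measure at most $5\lambda$. In particular, any ball contained in $R_t$ has radius at most $6\lambda$. Write $u=d(a,y)$. We may assume $u<2$.

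If $y\in K_1$ and $u>h$, the ball around $y$ of radius $\min\{u-h,2-u\}\le h$ lies in $K_1$, and therefore in $R_h$. This gives (i).

Let now $y\in K_2$ and $v=\min\{d(b,y),1\}$. If $v<7\lambda$, then (ii) follows from $u\ge h$. Otherwise put $t=v-7\lambda$. The ball $B_{7\lambda}(y)$ lies in $K_2$ and misses $B_t(b)$. It cannot be contained in $R_t$, so $u+7\lambda>1+\lambda+t$. This is (ii). ∎

**Lemma 4.3.** *Let $S$ be a nonempty Borel set of good points with $\operatorname{dist}(S,K\setminus S)\ge(1-\lambda)g$ and $\nu(S)\le(1+\lambda)g$. Then:*

- (i) *each point of $S$ is within distance $(1+3\lambda)g$ of a point outside $S$;*
- (ii) *$\operatorname{diam}S\le(1+4\lambda)g$;*
- (iii) *for $x,y\in S$, some point of $S$ is within distance $\frac35g$ of both.*

*Proof.* The ball $B_{(1+3\lambda)g}(x)$ has measure larger than $\nu(S)$, which gives (i). For $x,y\in S$, the balls $B_{(1-\lambda)g}(x)$ and $B_{5\lambda g}(y)$ lie in $S$ and their measures add up to more than $\nu(S)$. So they intersect, which gives (ii). The same argument for two balls of radius $\frac35g$ gives (iii). ∎

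### 4.2. Proof of Proposition 4.1

We call a nonempty proper subset $A\subset K$ a *block of size $g$* if $\operatorname{dist}(A,K\setminus A)=g>0$ and $\operatorname{diam}A\le\frac32g$. Put $\lambda=3\varepsilon$ and $\Lambda=33\lambda<10^{-3}$.

We will work at scales $\frac12\le g\le3^{n-1}$, with centres in $B_{12g}(o)$. By (4.1) these centres are good with parameter $\lambda$, both at scale $g$ and at scale $2g$.

**Step 1: The first block.** Let $A_0=\{y\in K_1:d(o,y)\le1+5\lambda\}$. By Lemma 4.2(i), its distance $g_0$ from its complement lies in $[1-11\lambda,1]$. Also $\nu(A_0)\le1+7\lambda$. By Lemma 4.3(ii), $A_0$ is a block of size $g_0$.

**Step 2: Every block has a partner.** Let $A\ni o$ be a block of size $g$. Choose $a\in A$ and $b\notin A$ with $d(a,b)=g$, and set
$$B=\{y\notin A:\ d(b,y)\le(1+5\lambda)g\}.$$
Apply Lemma 4.2(i) to the partition $\{A,K\setminus A\}$, first at $a$ and then at $b$. Since $\operatorname{diam}A\le\frac32g$, the first application shows that $A$ lies within distance $(1+5\lambda)g$ of $a$. The second gives $\operatorname{dist}(B,K\setminus B)\ge(1-11\lambda)g$.

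Thus $A$ and $B$ both have measure at most $(1+7\lambda)g$, and both satisfy the hypotheses of Lemma 4.3 with parameter $11\lambda$. Their diameters are at most $(1+2\Lambda)g$. For each $x\in A$ we can choose $\tau x\notin A$, and for each $x\in B$ we can choose $\tau x\notin B$, so that
$$d(x,\tau x)\le(1+\Lambda)g,\qquad\tau a=b,\qquad\tau b=a.$$
Lemma 4.2 applies with parameter $\Lambda$ to every pair $(x,\tau x)$. The partition is $\{A,K\setminus A\}$ if $x\in A$, and $\{B,K\setminus B\}$ if $x\in B$.

Let $x,x'\in A$ with $d(x,x')\le\frac35g$. Lemma 4.2(ii) gives
$$g+\min\{d(\tau x,\tau x'),g\}-13\Lambda g\le d(x,\tau x')\le\big(\tfrac85+\Lambda\big)g.$$
Hence $d(\tau x,\tau x')<\operatorname{dist}(B,K\setminus B)$, so $\tau x\in B$ if and only if $\tau x'\in B$. Since $\tau a\in B$, Lemma 4.3(iii) yields $\tau(A)\subset B$. The same argument yields $\tau(B)\subset A$.

**Step 3: The union is a block of double size.** Let $A'=A\cup B$. For $x\in A'$ and $z\notin A'$ we have $d(\tau x,z)\ge(1-\Lambda)g$. Lemma 4.2(ii) then gives $d(x,z)\ge(2-14\Lambda)g$. Moreover $\nu(A')\le(2+14\lambda)g$.

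We can therefore apply Lemma 4.3 at scale $2g$ with parameter $7\Lambda$. It shows that $A'$ is a block of size $g'=(2+O(\varepsilon))g$, where the implicit constant is absolute, and that $\frac32g\le g'\le3g$.

**Step 4: Distances between the two halves.** Let $x,x'\in A$. Apply Lemma 4.2(ii) to the pair $(x,\tau x)$ with $y=\tau x'$. Apply it also to the reversed pair $(\tau x',x')$ with $y=x$. By the diameter bounds, the truncation at $g$ costs at most $2\Lambda g$. The triangle inequality gives matching upper bounds, so
$$d(x,\tau x')=g+d(\tau x,\tau x')+O(\varepsilon g)=g+d(x,x')+O(\varepsilon g).\tag{4.3}$$
In particular $d(\tau x,\tau x')=d(x,x')+O(\varepsilon g)$.

**Step 5: Iteration.** Starting from $A_0$ we obtain blocks $A_{k+1}=A_k\cup B_k$, sizes $g_k$ and maps $\tau_k:A_k\to B_k$, for $0\le k<n$. Note that the error constants do not deteriorate, because Step 2 uses only the definition of a block.

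Define $P_k:\{0,1\}^k\to A_k$ by $P_0=o$ and
$$P_{k+1}(\alpha,0)=P_k(\alpha),\qquad P_{k+1}(\alpha,1)=\tau_kP_k(\alpha).$$
By (4.3), passing from $k$ to $k+1$ increases the error in (4.2) by $O(\varepsilon g_k)$. Since $\sum_{k<n}g_k\le3g_{n-1}$, the map $P=P_n$ is as required. ∎

## 5. Proof of Theorem 2.2

### 5.1. The lower bound

Let $0<\varepsilon\le\min\{10^{-5},2^{-n}\}$, and suppose that a measure $\mu$ satisfies (1.1) and is not 1-rectifiable. It suffices to show that $\eta_n(X)\le C\varepsilon2^n$ with an absolute constant $C$.

There is a Borel set of positive measure which meets every Lipschitz curve in a $\mu$-null set. By (1.1), each of almost all its points admits rational $\theta,r_0>0$ such that
$$\theta r\le\mu(B_r(x))\le(1+\varepsilon)\theta r\qquad\text{for }r\le r_0.$$
One pair $(\theta,r_0)$ works on a compact subset $K$ of positive measure. After dividing $\mu$ by $\theta$, we can apply Lemma 3.1 with $2M$ in place of $M$, where $M=4\cdot3^n$.

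Divide distances and measure by the resulting gap $g$. Then $K$, the restricted measure and the point $o=a$ satisfy the hypotheses of Proposition 4.1. We obtain a map $P:\{0,1\}^n\to X$ with
$$\big|\,\|P(\alpha)-P(\beta)\|-D(\alpha,\beta)\big|\le e,\qquad D(\alpha,\beta):=\sum_kg_k|\alpha_k-\beta_k|.$$
Since $\varepsilon\le2^{-n}$, the numbers $g_k$ are comparable to $2^k$ with absolute constants, and we may take $e=C\varepsilon2^n$.

Let $\mathbf 1_k$ be the vertex whose only nonzero coordinate is the $k$-th. The vectors
$$x_k:=\frac{P(\mathbf 1_k)-P(0)}{g_k+e}$$
lie in the unit ball. Given signs $\sigma_k$, put $\alpha_k=(1-\sigma_k)/2$, and let $\bar\alpha$ be the opposite vertex. Let $\varphi$ be a norming functional of $P(\bar\alpha)-P(\alpha)$. Every vertex $\beta$ satisfies $D(\alpha,\beta)+D(\beta,\bar\alpha)=D(\alpha,\bar\alpha)$, and therefore
$$D(\alpha,\beta)-2e\le\varphi\big(P(\beta)-P(\alpha)\big)\le D(\alpha,\beta)+e.$$
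Now $D(\alpha,\mathbf 1_k)-D(\alpha,0)=\sigma_kg_k$. Hence $\sigma_k\varphi(x_k)\ge1-4e/g_k$, and
$$\Big\|\sum_k\sigma_kx_k\Big\|\ge n-4e\sum_kg_k^{-1}\ge n-C\varepsilon2^n.$$
The signs were arbitrary, so $\eta_n(X)\le C\varepsilon2^n$. ∎

### 5.2. The upper bound

We use a compact piece of the example in [Bat]. Let $Z=\{0,1\}^{\mathbb N}$ carry the uniform product measure $\nu$ and the metric
$$d_Z(z,z')=\sum_{i\ge1}2^{-i}|z_i-z_i'|.$$
For fixed $z$, the variable $d_Z(z,\cdot)$ is uniformly distributed on $[0,1]$. So $\nu(B_r(z))=r$ for $r\le1$.

It follows that $\nu(S)\le\operatorname{diam}S$ for every set $S$, with equality for cylinders. Thus $\nu=\mathcal H^1$, the density of $Z$ is $\frac12$ everywhere, and $Z$ is purely 1-unrectifiable by Kirchheim's theorem.

Consequently, if $F:Z\to X$ satisfies $d_Z/L\le\|F(z)-F(z')\|\le d_Z$, then the measure $F_\#\nu$ shows that
$$\omega(X)\le L-1.\tag{5.1}$$

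Let $\eta>\eta_n(X)$ with $\eta+2^{2-n}\le\frac12$. By (2.1) there are $x_1,\dots,x_n$ in the unit ball with $\|\sum c_ix_i\|\ge(1-\eta)\sum|c_i|$. Extend them periodically and set $F(z)=\sum_i2^{-i}z_ix_i$.

If $j$ is the first index at which $z$ and $z'$ differ, the indices $i\ge j+n$ contribute at most $2^{1-n}d_Z(z,z')$ to the distance. Hence
$$\|F(z)-F(z')\|\ge(1-\eta-2^{2-n})\,d_Z(z,z').$$
Now (5.1) gives Theorem 2.2(ii). ∎

### 5.3. Proof of Corollary 2.3

Any $n=d+1$ vectors in a $d$-dimensional space satisfy a relation $\sum c_ix_i=0$ with $\max|c_i|=1$. If they lie in the unit ball, then
$$\Big\|\sum\operatorname{sign}(c_i)x_i\Big\|\le\sum(1-|c_i|)\le n-1.$$
So $\eta_{d+1}(X)\ge1$. Since $\eta_d(\ell_1^d)=0$, part (i) follows from Theorem 2.2.

Clarkson's inequality gives $\eta_2(\ell_p)\ge2-2^{1/p}$, and hence the lower bound in (ii). For the upper bound take $F(z)=(2^{-i}z_i)_i\in\ell_p$. A difference $x=F(z)-F(z')$ satisfies $\|x\|_1=d_Z(z,z')$ and $\|x\|_{1/2}\le12\|x\|_p$. By Hölder's inequality with $\vartheta=\frac{p-1}{2p-1}$,
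$$\|x\|_p\le\|x\|_1\le\|x\|_p^{1-\vartheta}\|x\|_{1/2}^{\vartheta}\le12^{p-1}\|x\|_p.$$
We conclude by (5.1). ∎

## 6. Sequences which are locally $\ell_p$

A tuple $(u_1,\dots,u_N)$ in $X$ is *$\varepsilon$-close to $\ell_p$* if
$$\Big|\,\big\|\textstyle\sum c_iu_i\big\|-|c|_p\Big|\le\varepsilon|c|_p\qquad\text{for all }c\in\mathbb R^N.$$

**Definition 6.1.** A sequence $(v_i)$ in $X$ is *locally $\ell_p$* if, for all $N$ and $\varepsilon>0$, the tuple $(v_{i+1},\dots,v_{i+N})$ is $\varepsilon$-close to $\ell_p$ for all large $i$.

**Proposition 6.2.** *Every space of trivial type contains a locally $\ell_1$ sequence. Every infinite-dimensional space contains a locally $\ell_2$ sequence.*

The difficulty is to pass from one almost isometric copy of $\ell_p^N$ to a better one without an intermediate loss. We do so by a slow rotation, an idea akin to the bending used in [COO].

*Proof.* **Step 1: Reduction to a chain of tuples.** It suffices to find tuples $u^q$, of nondecreasing lengths $n_q\to\infty$, and numbers $\varepsilon_q\to0$, such that $u^q$ is $\varepsilon_q$-close to $\ell_p$ and
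$$\|u_i^{q+1}-u_i^q\|\le\varepsilon_q\qquad\text{for }i\le n_q.$$
Indeed, list the tuples one after another. A far enough window of fixed length $N$ either lies in one tuple, or consists of the last entries of some $u^q$ and the first entries of $u^{q+1}$. Up to errors tending to zero, it consists of $N$ distinct entries of $u^q$.

We obtain such chains by finely sampling continuous paths of tuples.

**Step 2: Joining two copies of $\ell_1$.** A *block tuple* of $(e_j)$ is a tuple of disjointly supported linear combinations of the $e_j$, each with coefficients of $\ell_1$-norm one. If $(e_j)$ is $\varepsilon$-close to $\ell_1$, so are its block tuples.

We claim that for all $N$ and $\varepsilon\le\frac1{10}$ there is $L=L(N,\varepsilon)$ with the following property. Let $(e_j)$ and $(f_j)$ be $L$-tuples which are $\varepsilon$-close to $\ell_1$. Then there is a continuous path of $N$-tuples, all $5\varepsilon$-close to $\ell_1$, whose endpoints are entrywise within $\varepsilon$ of a block tuple of $(e_j)$ and of a block tuple of $(f_j)$.

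We use the finite form of James's distortion theorem [Jam64, Gie66]. It says that, given $C,N,\delta$, every sufficiently long tuple which is $C$-equivalent to the $\ell_1$ basis has nonzero disjointly supported combinations $y_1,\dots,y_N$ satisfying $\|\sum c_iy_i\|\ge(1-\delta)\sum|c_i|\|y_i\|$.

Equip $X\times X$ with the norm
$$|\!|\!|(x,y)|\!|\!|=\int_0^{2\pi}\|x\cos t+y\sin t\|\,dt.$$
This norm lies between $\pi\max\{\|x\|,\|y\|\}$ and $4(\|x\|+\|y\|)$. So James's theorem applies to the pairs $(e_j,f_j)$, and gives $2N$ blocks $(e_i',f_i')$. We normalize their coefficients in $\ell_1$.

For each $i$, one of the vectors $e_i'\pm f_i'$ has norm at least $\frac9{10}$. Keep $N$ indices for which the sign is the same. Replacing $(f_j)$ by $(-f_j)$ if necessary, we may assume that the sign is $+$. Put $h_i(t)=e_i'\cos t+f_i'\sin t$.

For $a\ge b\ge0$, the norm of $ae_i'+bf_i'$ is at least $\frac9{10}a-\frac{11}{10}b$, and also at least $\frac9{10}a-\frac{11}{10}(a-b)$. Averaging these bounds, and arguing symmetrically when $b\ge a$, we get $\|h_i(t)\|\ge\frac15$ on $[0,\frac\pi2]$.

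For any choice of signs, the function
$$t\mapsto\sum_i\|h_i(t)\|-\Big\|\sum_i\pm h_i(t)\Big\|$$
is nonnegative and $5N$-Lipschitz, and its integral over $[0,2\pi]$ is at most $9N\delta$. If $\delta$ is small, it is therefore at most $\varepsilon$ everywhere. By (2.1), the path $h_i(t)/\|h_i(t)\|$, $0\le t\le\frac\pi2$, proves the claim.

**Step 3: The case $p=1$.** Let $L_k=L(k,\frac1{10k})$. Since all $\eta_n(X)$ vanish, for each $k\ge2$ there is a tuple of length $L_{k-1}+L_k$ which is $\frac1{10k}$-close to $\ell_1$. Split it into an entrance of length $L_{k-1}$ and an exit of length $L_k$.

Step 2 joins the $k$-th exit to the $(k+1)$-st entrance by a path of $k$-tuples. This path ends near a block tuple of that entrance. The next path starts near a block tuple of length $k+1$ of the corresponding exit.

Join the former block tuple to the first $k$ entries of the latter by linear interpolation. The supports are disjoint, so all intermediate tuples are again block tuples. Concatenating and sampling gives the chain of Step 1.

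**Step 4: The case $p=2$.** For a centred Gaussian vector $G$ in a finite-dimensional subspace of $X$, put $\sigma(G)^2=\sup_{\|\varphi\|\le1}\mathbb E\,\varphi(G)^2$. The Gaussian Poincaré inequality gives $\operatorname{Var}\|G\|\le\sigma(G)^2$.

By Dvoretzky's theorem [Dvo61], $X$ contains arbitrarily long tuples which are $\frac12$-close to $\ell_2$. Hence there are independent Gaussian vectors $G_k$ with $\mathbb E\|G_k\|=1$ and with $\sigma(G_k)$ tending to zero as fast as we wish. Take independent copies $G_{k,i}$, and for $1\le i\le k$ and $0\le t\le\frac\pi2$ set
$$u_i^k(t)=\frac{G_{k,i}\cos t+G_{k+1,i}\sin t}{m_k(t)},\qquad m_k(t)=\mathbb E\|G_k\cos t+G_{k+1}\sin t\|.$$
By Jensen's inequality $m_k\ge2^{-1/2}$, and $m_k$ is 2-Lipschitz.

For $|c|_2=1$, the random variable $\|\sum_ic_iu_i^k(t)\|$ has mean 1 and variance at most $2\max\{\sigma(G_k),\sigma(G_{k+1})\}^2$. On the event that the $2k$ vectors involved have norm at most 2, it is Lipschitz in $(c,t)$ with a constant depending only on $k$.

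Apply Chebyshev's inequality to these $2k$ norms and on a finite net of pairs $(c,t)$. If the $\sigma(G_k)$ are small enough, then with probability at least $1-2^{-k-1}$ the whole $k$-th path is $\frac1k$-close to $\ell_2$. So some outcome works for all $k$. The $k$-th path ends at the first $k$ entries of the start of the next one, and Step 1 applies. ∎

For a locally $\ell_p$ sequence we can choose nondecreasing positive integers $N_i\to\infty$ such that, for all large $i$,
$$\text{any }N_i\text{ consecutive terms with indices}\ge i\text{ are }N_i^{-1}\text{-close to }\ell_p.\tag{6.1}$$
Note also that such a sequence is bounded.

## 7. Construction of the counterexamples

We say that a map $F$ from a compact metric space into $X$ is *asymptotically isometric* if $\|F(x)-F(x')\|/d(x,x')\to1$ uniformly as $d(x,x')\to0$. On compact subsets of small diameter, such a map is injective and preserves Hausdorff measures and densities.

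### 7.1. Proof of Theorem 2.4 for $m=1$

Let $(v_i)$ be locally $\ell_1$, and define $F:Z\to X$ by $F(z)=\sum_i2^{-i}z_iv_i$.

Let $j$ be the first index at which $z$ and $z'$ differ, and fix $N$. As $j\to\infty$, the terms with $j\le i<j+N$ give a vector whose norm is $1+o(1)$ times the sum of the moduli of its coefficients. The later terms contribute $O(2^{-N})d_Z(z,z')$. Hence $F$ is asymptotically isometric, and the image of a small cylinder is the required set. ∎

### 7.2. Proof of Theorem 2.5

We discretize the classical helix of von Neumann and Schoenberg [vNS41]. Let $\alpha=1/s\in(0,1)$ and let $(v_i)$ be locally $\ell_2$. Split the sequence into consecutive groups, the $n$-th of which consists of $2q_n$ vectors $v_{n,i},v_{n,i}'$, $0\le i<q_n$.

By (6.1), we can let $q_n\to\infty$ so slowly that any fixed number of consecutive groups is $o(1)$-close to $\ell_2$. With $\lambda_{n,i}=2^{n+i/q_n}$, set $F=\sum_{n\ge1}F_n$, where
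$$F_n(t)=q_n^{-1/2}\sum_i\lambda_{n,i}^{-\alpha}\big(\cos(\lambda_{n,i}t)\,v_{n,i}+\sin(\lambda_{n,i}t)\,v_{n,i}'\big).$$

Let $u=|t-t'|\in(2^{-n-1},2^{-n}]$. For every $l$ we have
$$\|F_l(t)-F_l(t')\|\le C2^{-l\alpha}\min\{1,2^lu\}.$$
So the groups with $|l-n|>K$ contribute at most $C2^{-K\min\{\alpha,1-\alpha\}}u^\alpha$ to $\|F(t)-F(t')\|$. The squared norm of the contribution of the other groups is $1+o(1)$ times the Riemann sum
$$\sum_{|l-n|\le K}q_l^{-1}\sum_i\lambda_{l,i}^{-2\alpha}\big(2-2\cos(\lambda_{l,i}u)\big).$$
Letting $n\to\infty$ and then $K\to\infty$, we find that, uniformly as $u\to0$,
$$\frac{\|F(t)-F(t')\|^2}{u^{2\alpha}}\longrightarrow\frac1{\log2}\int_0^\infty\frac{2-2\cos y}{y^{1+2\alpha}}\,dy\in(0,\infty).$$

Thus a multiple of $F$ is asymptotically isometric on $([0,1],|t-t'|^{1/s})$. On this space $\mathcal H^s$ is Lebesgue measure, and the density at interior points is $2r^s/(2r)^s=2^{1-s}$. The image of a short interval is the required arc. Its density is not 1, so for integer $s$ it is purely unrectifiable by Kirchheim's theorem. ∎

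### 7.3. Proof of Theorem 2.4 for $m\ge2$

Put $k=m-1$. On $\mathbb R^k\times Z$ consider the measure $\mu_0=2\,m!\,\mathcal L^k\times\nu$ and, for $A\ge1$, the metric
$$d_A\big((t,z),(t',z')\big)=A|t-t'|_1+A^{-k}d_Z(z,z').$$
The model for $m=2$ is Bate's counterexample to the Hausdorff density conjecture [Bat]. We include a short proof of the property we need.

**Lemma 7.1.** *Let $0<r\le A^{-k}$. Every $d_A$-ball of radius $r$ has $\mu_0$-measure $(2r)^m$. Every compact set of $d_A$-diameter at most $2r$ has $\mu_0$-measure at most $(2r)^m$.*

*Proof.* Write $b=A^{-k}$ and $\Psi(u)=(r-u)_+^k$. A ball has measure
$$2\,m!\,\frac{2^k}{k!}A^{-k}\int_Z\Psi(b\,d_Z(0,z))\,d\nu(z)=(2r)^m.$$

Now let $S$ be a nonempty compact set of diameter at most $2r$, and let $Z'$ be its projection to $Z$. For $z\in Z'$ define $h(z)\le r$ by requiring that the slice of $S$ over $z$ has the volume of an $\ell_1$-ball of radius $(r-h(z))/A$. The Brunn–Minkowski inequality, applied to the difference of two slices, gives
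$$h(z)+h(z')\ge b\,d_Z(z,z').$$

The function $\tilde h(z)=\inf_{z'\in Z'}\big(h(z')+b\,d_Z(z,z')\big)$ is $b$-Lipschitz. It is at most $h$ on $Z'$, and it satisfies the same inequality on all of $Z$. Applying that inequality to opposite points gives $\int\tilde h\,d\nu\ge b/2$.

Reveal the coordinates of $z$ one at a time. The $i$-th martingale difference of $\tilde h$ is conditionally symmetric and has modulus at most $b2^{-i-1}$. Since $\Psi$ is convex and nonincreasing,
$$\int\Psi(\tilde h)\,d\nu\le\mathbb E\,\Psi\Big(\frac b2+\sum_i\pm b2^{-i-1}\Big)=\int\Psi(b\,d_Z(0,z))\,d\nu.$$
By Fubini's theorem, $S$ has at most the measure of a ball. ∎

We cannot simply embed the product, because a fixed direction of $X$ need not be $\ell_1$-orthogonal to the vectors $v_i$. Instead we let the directions of $\mathbb R^k$ drift along the sequence. This slowly stretches $\mathbb R^k$, and we compensate by shrinking $Z$.

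**Step 1: The scales.** Let $(v_i)$ be locally $\ell_1$. Choose nondecreasing positive integers $K_n\to\infty$ with $K_n\le n/4$ and $K_n^2\le N_{\lfloor n/2\rfloor}$ for large $n$. Put
$$A_0=1,\qquad A_n=A_{n-1}\exp\Big(\frac1{4m\sqrt{K_n}}\Big),\qquad r_n=2^{-n}A_n.$$
Then $A_n/A_{n-1}\to1$, whereas $A_{n-K_n}/A_n\to0$.

Define $A(r)$ on $(0,1]$ by $A(r_n)=A_n$, with $\log A$ piecewise affine in $\log r$. The slopes are less than $\frac1{2m}$ in modulus and tend to zero. Hence the functions
$$\phi(r)=r/A(r),\qquad\psi(r)=rA(r)^k$$
are increasing. As $r\downarrow0$, both $\phi(\lambda r)/\phi(r)$ and $\psi(\lambda r)/\psi(r)$ tend to $\lambda$, uniformly for $\lambda$ in bounded sets. Define $w_j$ by $\psi(w_j)=2^{-j}$, so that $\frac14\le w_{j+1}/w_j\le\frac12$.

**Step 2: The map.** Let $W_n:\mathbb R\to[-2^{-n},2^{-n}]$ be the triangle wave with slope $\pm1$ whose corners are the odd multiples of $2^{-n}$. Put $a_n=A_n-A_{n-1}$. Consider the following functions on $\mathbb R^k\times Z$:

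- $a_nW_n(t_i)$, for $n\ge1$ and $1\le i\le k$, to which we assign the scale $r_n$;
- $w_jz_j$, for $j\ge1$, to which we assign the scale $w_j$.

List them as $f_1,f_2,\dots$ in order of nonincreasing scale, and set $F=\sum_lf_lv_l$. For two points $x=(t,z)$ and $x'=(t',z')$ write
$$\varrho=\sum_l|f_l(x)-f_l(x')|=\varrho_1+\dots+\varrho_k+\varrho_Z,$$
where $\varrho_i$ collects the terms in $t_i$ and $\varrho_Z$ the terms in $z$. We claim that, uniformly as $x$ and $x'$ approach each other,
$$|t_i-t_i'|=(1+o(1))\,\phi(\varrho_i),\qquad d_Z(z,z')=(1+o(1))\,\psi(\varrho_Z),\tag{7.1}$$
$$\|F(x)-F(x')\|=(1+o(1))\,\varrho.\tag{7.2}$$

Let $u=|t_i-t_i'|\in(2^{-n-1},2^{-n}]$. At most one of $W_1,\dots,W_{n-1}$ has a corner between $t_i$ and $t_i'$. Since $a_j=o(A_j)$ and $A_j\to\infty$, we get
$$\varrho_i=(A_n-1)u+O\Big(u\max_{j\le n}a_j+\sum_{j>n}a_j2^{-j}\Big)=(1+o(1))A_nu.$$
As $A_nu$ is comparable to $r_n$, this is the first formula in (7.1). The second follows from $w_j=2^{-j}A(w_j)^{-k}$, because $A$ varies slowly and both series have geometrically decaying tails.

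To prove (7.2), let $r_{n+1}<\varrho\le r_n$, and split the terms according to their scale.

- Among the functions of scale larger than $r_{n-K_n}$, those of the form $w_jz_j$ take the same value at $x$ and $x'$. The others contribute at most $A_{n-K_n}|t-t'|_1$ to $\varrho$, which is $o(\varrho)$ by (7.1).
- The functions of scale smaller than $r_{n+K_n}$ contribute $O(r_{n+K_n})=o(\varrho)$.
- The remaining functions have consecutive indices, all at least $n/2$, and there are $O(K_n)$ of them. So (6.1) applies to the corresponding vectors.

This proves (7.2).

**Step 3: The density.** Let $Q$ be the product of a small closed cube and a small cylinder. By (7.1) and (7.2), $F$ is injective on $Q$. Put $E=F(Q)$ and $\mu=F_\#(\mu_0\llcorner Q)$.

Observe that $d_{A(r)}(x,x')/r=|t-t'|_1/\phi(r)+d_Z(z,z')/\psi(r)$. Hence (7.1), (7.2) and Step 1 give
$$\|F(x)-F(x')\|=d_{A(r)}(x,x')+o(r)\qquad\text{as }r\downarrow0,$$
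uniformly over the pairs in $Q$ for which either distance is at most $3r$.

By Lemma 7.1, $\mu(S)\le(1+o(1))(\operatorname{diam}S)^m$ for sets of small diameter. So $\mu\le\mathcal H^m$. The lemma also shows that $\mu(B_r(y))/(2r)^m\to1$ at the image $y$ of every interior point of $Q$, and that the lower limit is positive at all other points of $E$. By [Fed69, 2.10.19], $\mathcal H^m\llcorner E\le\mu$. Therefore $\mathcal H^m\llcorner E=\mu$, and $E$ has density 1 almost everywhere.

**Step 4: Pure unrectifiability.** If $E$ were not purely unrectifiable, there would be a bi-Lipschitz map $f:T\to E$ with $T\subset\mathbb R^m$ compact and of positive measure. Let $y$ be a density point of $T$ and fix $\eta>0$. For small $r$, any two points of $T\cap B_r(y)$ are joined by a chain in $T$ with steps shorter than $\eta r$.

The image of such a chain has steps shorter than $C\eta r$. By (7.2) it cannot change any coordinate $z_j$ with $w_j>C'\eta r$. Thus $F^{-1}f(T\cap B_r(y))$ lies in the product of a cube of side $O(\phi(r))$ and a cylinder of measure $O(\psi(C'\eta r))$.

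Since $\phi(r)^k\psi(r)=r^m$, the set $f(T\cap B_r(y))$ has $\mathcal H^m$-measure at most $C''\eta r^m$ for small $r$, with $C''$ independent of $\eta$. This contradicts the bi-Lipschitz property when $\eta$ is small. ∎

## 8. A conjecture in higher dimensions

Theorem 2.5 leaves no room for a general density theorem in dimension $m\ge2$ in infinite-dimensional spaces. Sets of Hausdorff density *one* are more rigid, and Theorem 2.4 shows that nontrivial type is necessary for their rectifiability. We expect it to be sufficient.

**Conjecture 8.1.** *Let $X$ have nontrivial type. If $E\subset X$ is a Borel set with $\mathcal H^m(E)<\infty$ and density 1 almost everywhere, then $E$ is $m$-rectifiable.*

For $m=1$ this holds in every metric space [PT92]. For $m\ge2$ it was proved in Euclidean spaces by Marstrand [Mar61] and Mattila [Mat75], and in finite-dimensional strictly convex spaces by Wilson [Wil]. The argument of Section 4 relies on the linear growth of the measure, and we have not been able to extend it to $m\ge2$, even for arbitrary norms on $\mathbb R^n$.
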